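\documentclass[10pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CP}{\mathbf{C}P^2}
\newcommand{\CPb}{\overline{\mathbf{C}P^2}}
\newcommand{\HM}{\widehat{HM}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\FSW}{\mathrm{FSW}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\Tor}{\mathcal{I}}

\title[Exotic diffeomorphisms on $4$-manifolds with $b_2=4$]{Exotic diffeomorphisms of infinite order\\ on $4$-manifolds with $b_2=4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

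\begin{document}

\begin{abstract}
We prove that $\#2(S^2\times S^2)$ and $2\CP\#n\CPb$, for every $n\ge 2$, admit exotic diffeomorphisms of infinite order, and that their Torelli groups surject onto $\Z^\infty$. This was known for $n\ge 10$. The result covers all but two of the homeomorphism types of closed simply-connected smooth $4$-manifolds with $b_2^+=2$, and it has an analogue for every positive even $b_2^+$. The construction does not start from an exotic smooth structure. It compares two ways of undoing a double Gluck twist.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A diffeomorphism is \emph{exotic} if it is isotopic to the identity continuously but not smoothly. For a closed simply-connected $4$-manifold $X$, the exotic mapping classes are the nontrivial elements of the Torelli group $\Tor(X)$, the group of orientation-preserving mapping classes that act trivially on homology \cite{Quinn,GGHKP}. Ruberman \cite{Rub98} discovered that $\Tor(X)$ can be nontrivial. Qiu \cite{Qiu} found an element of infinite order for $X=2\CP\#10\CPb$, and Baraglia and Tomlin \cite{BT} showed that $\Tor(2\CP\#n\CPb)$ surjects onto $\Z^\infty$ for all $n\ge10$. We prove

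\begin{theorem}\label{thm:main}
Let $X$ be $\#2(S^2\times S^2)$, or $2\CP\#n\CPb$ with $n\ge2$. Then $X$ admits exotic diffeomorphisms of infinite order, and $\Tor(X)$ surjects onto $\Z^\infty$.

More generally, this holds for $\#m(S^2\times S^2)$ and $m\CP\#n\CPb$ whenever $m$ is even and $2\le m\le n$.
\end{theorem}

Here $\Z^\infty$ is the free abelian group of countably infinite rank. To our knowledge, the smallest closed simply-connected $4$-manifold previously known to carry an exotic diffeomorphism of infinite order was Qiu's, with $b_2=12$. The theorem lowers this to $b_2=4$, in both the spin and the non-spin case.

By the theorems of Freedman and Donaldson \cite{Don}, only two homeomorphism types with $b_2^+=2$ are missing from the theorem: $2\CP$ and $2\CP\#\CPb$. We do not settle these. Our method would need a $4$-manifold with $H_1=\Z$, $b_2^+=2$ and a basic class of square $10$ or $9$, that is, one above or on the Bogomolov--Miyaoka--Yau line.

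The usual construction \cite{Rub98,BK,Qiu} takes two homeomorphic manifolds with different gauge-theoretic invariants, stabilizes them until they are diffeomorphic, and compares reflections in the new summands. At $b_2=4$ one meets the following problems.
\begin{itemize}
\item No exotic $S^2\times S^2$ or $\CP\#\CPb$ is known to be detected by Seiberg--Witten invariants.
\item There are symplectic manifolds $M$ with the right Euler characteristic and signature whose fundamental group is killed by surgery on one loop. But this surgery does not provide a summand in which to reflect.
\item There is a diffeomorphism that sees the invariant of $M$ directly, but it only exists after blowing up the surgered manifold.
\end{itemize}
We get around them with a torus $T\subset X$ on which one curve bounds two compressing discs. Compressing gives two spheres, and surgery on the spheres gives two manifolds $M$ and $M'$. A certain torus surgery on $T$ is the double Gluck twist on either sphere, so it can be undone in two ways. The difference is a diffeomorphism $f$ of $X$. After a blow-up the single twist can be undone as well, which lets us factor $f$. A parity argument then shows that $f$, or a companion of it, has nonzero family invariant as soon as $\SW(M)\not\equiv\SW(M')$ mod $2$.

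Several ingredients come from earlier work. Iwase \cite{Iwase} described Gluck twists as torus surgeries, and Naylor and Schwartz \cite{NS} used this to compare the Gluck twists of spheres that agree after adding a tube. Their argument suggested ours. The tubing in Lemma \ref{lem:discs} follows Baykur and Sunukjian \cite{BS16}, the single twist is a form of Gompf's fishtail twist \cite{Go10}, and our symplectic model is that of Fintushel, Park and Stern \cite{FPS}.

We also mention that Kang, Park and Taniguchi \cite{KPT} have recently found exotic diffeomorphisms of all homotopy $4$-spheres and homotopy $K3$ surfaces. Their mapping class on $S^4$ has order two and is detected by a $\Z/2$-valued invariant, and their results do not cover the manifolds of Theorem \ref{thm:main}. For reducible manifolds with odd $b_2^+$, see \cite{Bar}.

\subsection{Prerequisite}

Manifolds are smooth, compact and oriented. Homotopic loops in a $4$-manifold are isotopic. In particular, surgery on a loop in a simply-connected $4$-manifold is a connected sum with an $S^2$-bundle over $S^2$. If $\partial E=T^3$ and $\lambda\in H_1(\partial E)$ is primitive, $E(\lambda)$ denotes the result of gluing $T^2\times D^2$ to $E$ so that $\lambda$ bounds the disc. When $H_1$ has no torsion we identify a $\mathrm{Spin}^c$-structure with its first Chern class $c$, and on a closed manifold we put $d(c)=(c^2-2\chi-3\sigma)/4$.

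Let $X$ be closed and simply connected with $b_2^+\ge2$, and suppose $d(c)=-1$ and $c^2>0$. For every metric the self-dual harmonic part of $c$ has norm at least $\sqrt{c^2}$. So the pairs $p=(\text{metric},\text{perturbation})$ whose perturbation is smaller in $L^2$ than a fixed constant form a contractible, diffeomorphism-invariant set without reducible solutions. For $f\in\Tor(X)$, let $\FSW(f,c)\in\Z$ be the signed count of solutions along a generic path from $p$ to $f^*p$ in this set \cite{Rub98,Qiu,BT}. This is a homomorphism in $f$, and it is natural up to sign under diffeomorphisms. By compactness it vanishes for all but finitely many $c$ when $f$ is fixed. If $b_2^+>2$ there are no chambers, and the same holds without the condition $c^2>0$.

We will cut along $Y=S^3$, $\#2(S^1\times S^2)$ or $T^3$. Write $\HM(Y)$ for the monopole Floer group of the $\mathrm{Spin}^c$-structure with $c_1=0$, and $\TT\cong H^1(Y;\R)/H^1(Y;\Z)$ for its torus of flat connections. We use the small perturbations of \cite[\S\S36--37]{KM}. On reducible configurations they are pulled back from a perfect Morse function on $\TT$.

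Given a closed manifold $Z\cup_YA$ with a $\mathrm{Spin}^c$-structure, puncture the pieces to get cobordisms $S^3\to Y\to S^3$. The map $\HM(Z)$ applied to the generator gives a class $\Psi(Z)\in\HM(Y)$. If $A$ carries no reducible solutions, the mixed map $\overrightarrow{HM}(A)$ gives a homomorphism $\Phi(A)\colon\HM(Y)\to\Z$. When $b_2^+(A)\ge2$, $d(c)=0$ and $c$ is determined by its two restrictions, the composition law \cite[\S\S3.5--3.6, 26--27]{KM} says that
\begin{equation}\label{eq:KM}
\SW(Z\cup_YA,c)=\pm\,\Phi(A)\,\Psi(Z).
\end{equation}
Now let $f$ be a diffeomorphism of one piece which is the identity near the boundary and preserves the $\mathrm{Spin}^c$-structure and the homology orientation. Data $p$ and $f^*p$ define the same chain map, because we divide by the full gauge group and sum over all components of the configuration space. Hence the chain homotopy given by a path from $p$ to $f^*p$ is itself a chain map. It defines $\Psi(Z,f)$ or $\Phi(A,f)$, with the degree shifted by one.

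\begin{prop}\label{prop:glue}
Let $X=Z\cup_YA$ be closed and simply connected with $b_2^+(A)\ge2$, and assume that $H_2(Y)\to H_2(X)$ is zero. Suppose that $d(c)=-1$, $c^2>0$ and $(c|_A)^2>0$. Let $f$ act trivially on $H_2(X)$ and be supported in the interior of $Z$, respectively of $A$. Then, for small perturbations,
\[
\FSW(f,c)=\pm\,\Phi(A)\,\Psi(Z,f),\qquad\text{respectively}\qquad \FSW(f,c)=\pm\,\Phi(A,f)\,\Psi(Z),
\]
with a sign that does not depend on $f$.
\end{prop}

\begin{proof}
This is \eqref{eq:KM} with one more parameter, as in Lin's gluing theorem \cite{Lin}; see also \cite[\S6]{KLMM}. Our hypotheses are different, so we go through the argument. The first cohomology of each piece injects into $H^1(Y)$, so $f$ preserves the homology orientations. The map $H^1(Y)\to H^2(X)$ is zero, so $c$ is determined by its restrictions.

Take the path of data to be constant on the piece where $f$ is the identity, and insert a neck of length $l\in[0,\infty]$ along $Y$. Suppose that there is no reducible solution on $X$ for finite $l$, and none on $A$. We count the ends of the one-dimensional moduli space over the square $[0,1]\times[0,\infty]$, using the compactness and gluing theorems for parameterized moduli spaces in \cite[\S\S24--27]{KM}. The sides $\{0\}\times[0,\infty]$ and $\{1\}\times[0,\infty]$ are identified by $f$, and their contributions cancel. The side $l=0$ contributes $\FSW(f,c)$. At $l=\infty$ we find the broken solutions that appear in the proof of \eqref{eq:KM}, with the moduli spaces of one piece replaced by their parameterized versions. They contribute the right-hand side.

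It remains to exclude reducibles. If $F$ is the curvature of the determinant line of a reducible solution on $X$, then
\[
4\pi^2c^2=\int\bigl(|F^+|^2-|F^-|^2\bigr).
\]
Away from the cylindrical parts, the equation bounds $\int|F^+|^2$ in terms of the size of the perturbations. Over a cylinder the integral is a fixed positive multiple of the increase of the Chern--Simons--Dirac functional. The perturbed functional does not increase, so this term is bounded above by a multiple of the oscillation of the Morse function on $\TT$. Both bounds are independent of $l$ and tend to zero with the perturbations, contradicting $c^2>0$. The same argument applies to $A$ with cylindrical ends, since $(c|_A)^2>0$. It also applies while the perturbations on the neck are scaled to zero, so the count at $l=0$ is made in the chamber that defines $\FSW$.
\end{proof}

\section{Holonomy of reducible solutions}

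Let $\partial Z=Y$ and $b_2^+(Z)=0$, and attach a cylindrical end to $Z$. The gauge classes of finite-energy anti-self-dual $\mathrm{Spin}^c$-connections form a torus $\mathcal R$ of dimension $b_1(Z)$, which is cut out transversally. When a diffeomorphism $f$ of $Z$ is given, we let $\mathcal R$ instead be the union of these tori over a path of metrics from $g$ to $f^*g$, closed up by $f$. In both cases the limit on the end gives a map $r\colon\mathcal R\to\TT$. Put $H=\natural2(S^1\times D^3)$.

\begin{lemma}\label{lem:red}
Let $Y$ be $\#2(S^1\times S^2)$ or $T^3$. The top nonzero degree of $\HM(Y)$ is isomorphic to $H_2(\TT)$. If $\dim\mathcal R=2$ and $\Psi(Z)$, or $\Psi(Z,f)$, lies in this degree, then it equals $r_*[\mathcal R]$ up to a sign fixed by the orientation conventions. This applies to $\Psi(H)$ and to $\Psi(T^2\times D^2)$.
\end{lemma}

\begin{proof}
We use the complexes of \cite[\S\S36--37]{KM}. There are no irreducible critical points, and there is one tower of reducible generators over each critical point of the Morse function on $\TT$. The top degree of $\HM(Y)$ is freely generated by the first boundary-unstable generators over the critical points of index two, and no differential of the reducible complex hits these generators. This identifies the top degree with $H_2(\TT)$, and shows that the coefficient of such a generator in $\Psi$ counts reducible solutions only.

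A reducible solution is a connection asymptotic to the critical point, together with a line in the kernel of a weighted Dirac operator. The signed number of these connections is the intersection number of $r$ with the stable manifold of the critical point. Since the moduli space has dimension zero, the kernel is a single complex line for each of them. This proves the formula.

Finally, $H$ and $T^2\times D^2$ have metrics of nonnegative scalar curvature, positive somewhere, for which all connections in $\mathcal R$ are flat and have invertible Dirac operators. So the moduli spaces just described have dimension zero, and $\Psi$ lies in the top degree.
\end{proof}

\begin{definition}\label{def:hol}
In the setting of Proposition \ref{prop:glue}, suppose that
\[
Z=\bigl((S^2\times D^2)\,\natural\,(S^1\times D^3)\bigr)\#\CPb
\]
and that $c$ takes the value $\pm1$ on the exceptional sphere. Let $x\subset Y$ be a loop generating the kernel of $H_1(Y)\to H_1(Z)$, and let $D$ be a $2$-chain in $Z$ bounded by $x$. For $f$ supported in $Z$ and acting trivially on $H_2(X)$, the \textbf{holonomy number} of $f$ is
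\[
\hol(f)=\tfrac12\langle c,\,f(D)-D\rangle .
\]
\end{definition}

\subsection{Three formulas for the family invariant}

\begin{lemma}\label{lem:hol}
In the setting of Definition \ref{def:hol}, let $M=H\cup_YA$, and write $c$ also for the extension of $c|_A$ to $M$. Then $\FSW(f,c)=\pm\,\hol(f)\,\SW(M,c)$, with a sign independent of $f$.
\end{lemma}

\begin{proof}
Up to a constant depending on $Y$, the degree of $\Psi$ is $(c^2-2\chi-3\sigma)/4$, evaluated on the piece. This is $1/2$ for $H$ and $(-1-4+3)/4=-1/2$ for $Z$. So $\Psi(Z,f)$ lies in the same degree as $\Psi(H)=\pm[\TT]$, and Lemma \ref{lem:red} gives $\Psi(Z,f)=\pm\deg(r)\,\Psi(H)$.

For each metric, $r$ maps the circle of anti-self-dual connections bijectively onto a circle in $\TT$ on which the holonomy along $x$ is constant. Hence $\deg r$ is the number of times this holonomy winds along the path of metrics. Extend $D$ over the end by a half-cylinder. Up to a constant, the holonomy is then $\frac{i}{4\pi}\int_DF\in\R/\Z$, where $F$ is the curvature of the determinant line. Along the path $F$ changes to $f^*F$, so the integral changes by $\frac{i}{4\pi}\int_{f(D)-D}F=\hol(f)$. Now apply Proposition \ref{prop:glue} and \eqref{eq:KM}.
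\end{proof}

The second formula is a family version of the theorem of Morgan, Mrowka and Szab\'o \cite{MMS}.

\begin{lemma}\label{lem:affine}
Let $\partial E=T^3$, let $x,\beta$ be part of a basis of $H_1(\partial E)$, and fix a $\mathrm{Spin}^c$-structure on $E$. Suppose that for $0\le k\le3$ it has an extension $c_k$ to $E(x+k\beta)$ satisfying the hypotheses of Proposition \ref{prop:glue} with $A=E$. Then there are signs $\epsilon_k$ such that
\[
k\longmapsto\epsilon_k\,\FSW(h,c_k)
\]
is an affine function for every diffeomorphism $h$ that is supported in the interior of $E$ and acts trivially on the homology of these fillings.
\end{lemma}

\begin{proof}
For the filling along $\lambda$, the map $r$ embeds $\mathcal R$ as a subtorus of $\TT$ on which the holonomy along $\lambda$ is constant. This subtorus is Poincar\'e dual to $\lambda\in H_1(T^3)=H^1(\TT)$. By Proposition \ref{prop:glue} and Lemma \ref{lem:red}, $\FSW(h,c_k)=\epsilon_k\,\Phi(E,h)\,\PD(x+k\beta)$.
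\end{proof}

\begin{lemma}\label{lem:blowup}
Let $f\in\Tor(X)$ be the identity on a ball, let $d(c)=-1$, and let $e$ be the exceptional class of $X\#\CPb$. If $c^2>1$ or $b_2^+>2$, then $\FSW(f\#\mathrm{id},c+\PD(e))=\pm\FSW(f,c)$.
\end{lemma}

\begin{proof}
For $b_2^+>2$ this is the family blow-up formula \cite{Liu,Tom}. For $c^2>1$, apply Proposition \ref{prop:glue} with $Y=S^3$. The ball and the punctured $\CPb$ both give the generator of $\HM(S^3)$ \cite[\S39]{KM}.
\end{proof}

\section{Proof of the main theorem}

\subsection{A torus with two compressing discs}

A \emph{compressing disc} for a surface in a $4$-manifold is the core of an embedded $D^2\times I$ that meets the surface exactly in $\partial D^2\times I$.

Let $R$ be a null-homologous sphere in a closed simply-connected manifold $X$, and let $M$ be the result of surgery on $R$. Then $H_1(M)=\Z$. Both $H_2(X)$ and $H_2(M)$ are the quotient of $H_2(X\setminus\nu R)$ by the radical of its intersection form, and we use this to identify $\mathrm{Spin}^c$-structures on $X$ and $M$. Since $\chi(M)=\chi(X)-2$, a class with $d=-1$ on $X$ has $d=0$ on $M$.

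\begin{theorem}\label{thm:criterion}
Let $X$ be closed and simply connected with $b_2^+\ge2$, and let $d(c)=-1$ and $c^2>1$. Suppose that
\begin{enumerate}
\item[1)] $T\subset X$ is a null-homologous torus with compressing discs $W$ and $W'$ that agree near their common boundary, a nonseparating curve $\beta$;
\item[2)] the manifolds $M$ and $M'$, obtained by compressing $T$ along $W$ or $W'$ and then doing surgery on the resulting sphere, satisfy
\[
\SW(M,c)\not\equiv\SW(M',c)\pmod2.
\]
\end{enumerate}
Then the homomorphism $\FSW(\,\cdot\,,c)\colon\Tor(X)\to\Z$ is nonzero.
\end{theorem}

\begin{proof}
We may assume that $\SW(M,c)$ is odd.

\smallskip\emph{Step 1: the twists.} Let $E$ be the exterior of $T$. Let $x$ and $y$ be the two coordinate circles of $T^2$. Identify $\partial E$ with $T^2\times\partial D^2$ so that the meridian of $T$ is $x\times\mathrm{pt}$ and both discs are attached along $\beta=\mathrm{pt}\times\partial D^2$ with the product framing. Put
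\[
\Gamma=(x\cup y)\times0,\qquad C=(T^2\times D^2)\setminus\nu\Gamma .
\]
Then $C$ is a collar of $T^2\times\partial D^2$ with a $2$-handle attached along $\beta$. So $W$ and $W'$ give two embeddings of $C$ into $E$, which agree on a collar of $\partial E$.

Let $\rho\colon S^1\to S^1$ have degree one and equal $1$ near the base point, and define
\[
\theta(s,t,z)=(s,t,\rho(s)z)
\]
on $T^2\times D^2$. This map is the identity near $y\times D^2$. It fixes $x\times0$ pointwise and changes its normal framing by the generator of $\pi_1SO(3)=\Z/2$. We can therefore isotope $\theta^2$, in a neighborhood of $\Gamma$, until it is the identity near $\Gamma$. This gives a diffeomorphism $v$ of $C$.

Blow up at a point of $y\times D^2$ in the common collar. We mark blown-up manifolds with a hat, and write $e$ for the exceptional class. By general position there is a loop of embeddings of $\Gamma$ in $(T^2\times D^2)\#\CPb$, constant near $y\times0$, in which $x\times0$ sweeps out the class $e$. Extend it to an ambient isotopy that is fixed near the boundary and near $y\times 0$, and let $\pi$ be its final map. Since $w_2(e)\ne0$, the map $\pi$ also changes the framing of $x\times 0$ by the generator. So $\pi\theta$ can be made the identity near $\Gamma$. This gives a diffeomorphism $u$ of $\hat C$.

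Both $u$ and $v$ are the identity near the inner boundary $Y=\partial\nu\Gamma$. Near the outer boundary, $u=\theta$ and $v=\theta^2$. So $w=v^{-1}u^2$ is the identity near all of $\partial\hat C$. Let $\alpha,\delta\in H_2(\hat C,\partial\hat C)$ be the classes of the radial annulus $x\times[0,1]$ and of the disc $\mathrm{pt}\times D^2$. In this group $u$ and $v$ fix $\delta$ and $e$, and with suitable orientations
\[
u_*\alpha=\alpha+\delta+e,\qquad v_*\alpha=\alpha+2\delta .
\]
It follows that
\begin{equation}\label{eq:shift}
(u^{-k}wu^k)_*\alpha=\alpha+2e\qquad\text{for all }k.
\end{equation}

Use the embedding given by $W$ to extend $u,v,w$ by the identity over $\hat E$. The embedding given by $W'$ yields $u',v',w'$ in the same way. Put
\[
f=v'^{-1}v,\qquad g=u'^{-1}u .
\]
These are the identity near $\partial E$. From $v=u^2w^{-1}$ and $v'=u'^2w'^{-1}$ we get
\begin{equation}\label{eq:factor}
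f=w'\cdot g\cdot(u^{-1}gu)\cdot w^{-1}.
\end{equation}

\smallskip\emph{Step 2: homology.} Let $R$ be the sphere obtained from $T$ and $W$, and let $A=E\setminus C$. Then $A$ is the exterior in $X$ of the union of $R$ and an arc. Hence $M=H\cup_YA$ and $\hat X=Z\cup_YA$, with $Z$ as in Definition \ref{def:hol}. The group $H_2(\hat X)$ is generated by $e$ and classes from $A$. So it is the quotient of $H_2(\hat E)$ by its radical, and $H_2(\partial\hat C)$ maps to zero in it. The maps $u$ and $v$ fix $A$, and they fix $e$ modulo $H_2(\partial\hat C)$. They therefore act trivially on this quotient, and the same holds for $u'$ and $v'$.

Let $\mathcal G$ be the group of diffeomorphisms of $\hat E$ that are the identity near the boundary and act trivially on $H_2(\hat X)$. It is normalized by $u$ and $u'$, and it contains $f$, $g$, $w$, $w'$ and $u'^{-k}u^k$. Put $\hat c=c+\PD(e)$, so that $\hat c^2>0$. Define homomorphisms $\varphi_k\colon\mathcal G\to\Z$ by
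\[
\varphi_k(h)=\FSW(u^{-k}hu^k,\hat c)=\FSW(u'^{-k}hu'^k,\hat c).
\]
The two expressions agree because the two elements are conjugate in $\mathcal G$.

\smallskip\emph{Step 3: the invariants.} In Definition \ref{def:hol} take $D$ to be the annulus $\alpha$ together with a meridian disc of $T$. By \eqref{eq:shift}, $\hol(u^{-k}wu^k)=\langle\hat c,e\rangle=-1$ for all $k$. Lemma \ref{lem:hol}, applied to each of the two discs, gives
\begin{equation}\label{eq:w}
\varphi_k(w)=\pm\SW(M,c),\qquad\varphi_k(w')=\pm\SW(M',c),
\end{equation}
with signs independent of $k$.

The map $u^k$ extends to a diffeomorphism from $\hat X=\hat E(x)$ to $\hat E(x+k\beta)$. It preserves $\hat c|_{\hat E}$, since $H_1(\hat E)=\Z$ has no torsion, and it conjugates $u^{-k}hu^k$ to $h$. By Lemma \ref{lem:affine}, $\epsilon_k\varphi_k(h)$ is affine in $k\in\{0,1,2,3\}$ for every $h\in\mathcal G$. As $\varphi_k(w)$ is a nonzero constant, the signs $\epsilon_k$ are all equal. Thus $\varphi_k(g)=a+kb$ for some integers $a$ and $b$. Now \eqref{eq:factor} and \eqref{eq:w} give
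\[
\varphi_k(f)=2a+(2k+1)b+n,
\]
where $n=\varphi_0(w')-\varphi_0(w)$ is odd. If $\varphi_0(f)$ and $\varphi_2(f)$ were both zero, we would have $b=0$ and then $n=-2a$. So one of them is nonzero.

Since $u^2=vw$, we have $\varphi_2(f)=\varphi_0(v^{-1}fv)$. Both $f$ and $v^{-1}fv$ are words in $v$ and $v'$, so they are blow-ups of diffeomorphisms of $X$ that act trivially on homology. Lemma \ref{lem:blowup} completes the proof.
\end{proof}

\subsection{Finding the two discs}

Let $N$ be closed and simply connected, and let $T_0\subset N$ be a null-homologous torus with exterior $E_0$. Then $H_1(E_0)=\Z$. The kernel $\Pi$ of $H_1(\partial E_0)\to H_1(E_0)$ determines a normal framing of $T_0$, and it projects isomorphically to $H_1(T_0)$. For primitive $\lambda\in\Pi$, let $N_\lambda$ be the result of surgery on the corresponding loop in $T_0$. We frame the loop by its normal direction in $T_0$ together with the normal framing of $T_0$.

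Let $J$ be the knot $8_{20}$. It is fibered of genus two, it has unknotting number one, and its Arf invariant is zero because its determinant is $9$.

\begin{lemma}\label{lem:discs}
The manifold $X=N_\lambda$ contains a torus and two discs as in condition 1) of Theorem \ref{thm:criterion}, such that $M=E_0(\lambda)$ and $M'$ is the knot surgery of $M$ along the core torus using $J$. The resulting isometry $H_2(M)\cong H_2(X)\cong H_2(M')$ is the identity on classes from $E_0$.
\end{lemma}

\begin{proof}
\emph{Two bands.} A crossing change is a band sum with a meridian. So $J$ is obtained from a Hopf link $\Lambda=U\cup m$ by an oriented band sum along a band $b_1$. Let $b_0$ be the band in the Hopf annulus whose band sum is the unknot. We write $\Lambda_i$ for the band sum along $b_i$.

The exterior of $\Lambda$ is $T^2\times I$. After twisting along $\partial\nu m$, which does not change the knot type of $\Lambda_1$, we may assume that the bands agree near their ends and that their cores are homotopic relative to the ends. Then isotopies and self-crossings of the band turn $b_1$ into $b_0$ with some number $j$ of full twists. A self-crossing of the band is a pass move, which preserves the Arf invariant \cite{Kau}. By the skein relation, a full twist changes the Arf invariant by the linking number of $\Lambda$. Hence $j$ is even.

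Let $V$ be the exterior of a small meridian $m'$ of $U$ that avoids all of this. It is a solid torus with core $U$. Identify $\nu T_0$ with $S^1\times V$ so that the zero-framed longitude of $V$ is $\lambda$.

\smallskip\emph{One surface.} Place the cores of the bands in $0\times V$, and frame them by the $S^1$-direction, the width of the band and the normal of the band. In $S^1\times V$ a self-crossing is realized by an isotopy, and two full twists can be removed because $\pi_1SO(3)=\Z/2$. So the two framed arcs are isotopic in the complement of $S^1\times\Lambda$, relative to their ends. After narrowing the bands, we obtain an interval $I$ around $0$ and a diffeomorphism $h$ of $N$, supported in $S^1\times V$ and equal to the identity near $S^1\times\Lambda$, with
\[
h(s,b_1(t,t'))=(s,b_0(t,t'))\qquad\text{for $s$ near $I$}.
\]
It also matches the normals of the bands.

Let $G_i$ be the genus-two surface obtained by tubing $S^1\times\Lambda$ along the $1$-handle $I\times b_i$. It contains the loop $0\times\Lambda_i$. Away from this loop it has the compressing disc
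\[
W_i=\overline{S^1\setminus I}\times(\text{core of }b_i),
\]
and compressing along $W_i$ gives the torus $S^1\times\Lambda_i$. The map $h$ takes $G_1$ to $G_0$ and $0\times\Lambda_1$ to $0\times\Lambda_0$, and $h(W_1)$ agrees with $W_0$ near the boundary. Frame $\Lambda_i$ by the normal of the band along its edges, and by a fixed framing of $\Lambda$ elsewhere. The self-linking number of this framing does not depend on the band, and we arrange that it is zero. Then $h$ also matches the zero framings.

Do surgery on $0\times\Lambda_0$, framed by the $S^1$-direction and the zero framing. This turns $N$ into $X$. Replacing an annulus in $G_0$ by two discs in the new $D^2\times S^2$ turns $G_0$ into a torus $T$. Put $W=W_0$ and $W'=h(W_1)$.

\smallskip\emph{The two surgeries.} Up to $h$, the two compressed spheres are obtained from the tori $S^1\times\Lambda_i$ by this surgery on $0\times\Lambda_i$. The exterior of such a sphere is the exterior of the torus, with the zero-framed Dehn filling of $\Lambda_i$ performed over an interval of $S^1$. Completing the filling over the rest of $S^1$ adds one $S^1\times D^3$. So surgery on the sphere gives $E_0\cup(S^1\times V_i)$, where $V_i$ is zero-surgery on $\Lambda_i\subset V$.

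For $i=0$ this is $E_0(\lambda)$. The meridian of the sphere has infinite order in its first homology, so the sphere, and hence $T$, is null-homologous. For $i=1$ we have $V_1=S^3_0(J)\setminus\nu m'$, which gives the knot surgery of \cite{FS}. The last assertion holds because $h$ is the identity on $E_0$.
\end{proof}

\subsection{A torus in a homotopy $S^2\times S^2$}

We first record a version of Thurston's construction of symplectic forms. The multiplicity of a surgery on a Lagrangian torus is the coefficient of the meridian in the surgery slope, with respect to the Lagrangian framing.

\begin{lemma}\label{lem:symp}
Let $M$ be obtained from a closed symplectic $4$-manifold by a surgery of multiplicity $p\ge1$ on a Lagrangian torus $L$. If the core torus is nonzero in $H_2(M;\R)$, then $M$ has a symplectic form for which the core and the nearby parallel copies of $L$ are symplectic.
\end{lemma}

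\begin{proof}
The surgery replaces a Weinstein neighborhood $T^2\times D^2$ by $O=(T^2\times D^2)/\Z_p$, compatibly with the fibrations by tori. Here $\Z_p$ acts by translations of $T^2$ and rotations of $D^2$. The area form of $T^2$ descends to $O$. Since $H^2(O;\R)=\R$ and the core is essential, it extends to a closed form $\zeta$ on $M$.

The original form $\omega$ is exact on the Weinstein neighborhood. Cutting off a primitive by a function on $D^2$ gives a closed form $\omega'$ on $M$ that vanishes on every fiber of $O$ and equals $\omega$ outside a compact set $O'\subset\operatorname{int}O$. Let $\tau$ be the form on $O$ induced by a rotation-invariant, compactly supported $2$-form on $D^2$, chosen so that $\zeta\wedge\tau\ge0$ with strict inequality on $O'$. Then
\[
(\omega'+\varepsilon\zeta+t\tau)^2=(\omega'+\varepsilon\zeta)^2+2\varepsilon t\,\zeta\wedge\tau .
\]
This is positive everywhere if we first take $\varepsilon>0$ small and then $t$ large. On the fibers of $O$ the form restricts to $\varepsilon\zeta$.
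\end{proof}

Let $F_i$, $i\in\Z/4$, be one-holed tori with standard curves $a_i,b_i$. Put $\Sigma=F_1\cup F_3$ and $\Sigma'=F_2\cup F_4$. Then $\Sigma\times\Sigma'$ is the union of the four products $F_i\times F_{i-1}$. Each contains the Lagrangian tori $a_i\times a_{i-1}'$ and $b_i\times a_{i-1}''$, where the primes denote disjoint parallel copies. Luttinger surgeries on them, in the directions $a_i$ and $b_i$ and with suitable signs, turn $F_i\times F_{i-1}$ into an $F_i$-bundle $P_i$ over $F_{i-1}$ \cite{ADK}. Its monodromy is trivial along $a_{i-1}$, and along $b_{i-1}$ it is the monodromy $\phi$ of the trefoil $\kappa$. Doing all eight surgeries gives the homology $S^2\times S^2$ of \cite{FPS}.

We do seven of them and leave out the one on $L=a_1\times a_4'$. Call the resulting symplectic manifold $M_0$. Let $E_0$ be the exterior of $L$ in $M_0$, and let
\[
N=E_0(a_1),
\]
where $a_1$ stands for its Lagrangian push-off. These closed manifolds have $\chi=4$ and $\sigma=0$.

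Let $B=S^1\times S^3_0(\kappa)$. It is a torus bundle over $T^2$ with section $S^1\times m$, where $m$ is a meridian of $\kappa$. Let $B^*$ denote any result of surgery on the two loops $S^1\times\mathrm{pt}$ and $\mathrm{pt}\times m$, made disjoint and given arbitrary framings. The next lemma also follows from work of Akbulut \cite{Akb} and Tange \cite{Tange}; we give a direct proof.

\begin{lemma}\label{lem:B}
$B^*$ is diffeomorphic to $S^2\times S^2$.
\end{lemma}

\begin{proof}
Suppose that $Y'$ is an integral surgery on a knot in a $3$-manifold $Y$. The double of the trace is both the surgery of $S^1\times Y$ on the knot and the surgery of $S^1\times Y'$ on the dual knot. Two consecutive surgery coefficients give the two framings of the loop in $S^1\times Y$.

For the core of $S^3_j(\kappa)$, the slopes $\infty$ and $j+1$ of $\kappa$ are consecutive integral surgeries. So surgery on the core in $S^1\times S^3_j(\kappa)$, with either framing, is also a surgery on the core in $S^1\times S^3$ or in $S^1\times S^3_{j+1}(\kappa)$. We may take $\kappa$ right-handed, so that $S^3_5(\kappa)$ is a lens space \cite{Moser}. Starting at $j=0$, we find that surgery on $\mathrm{pt}\times m\subset B$ is a surgery on $S^1\times Y$ along a generator of $\pi_1(Y)$, where $Y$ is $S^3$ or a lens space.

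This manifold has fundamental group $\Z$. The other loop generates it, so it is isotopic to $S^1\times\mathrm{pt}$. Its two framings in $S^1\times Y$ are exchanged by the map $(s,y)\mapsto(s,s\cdot y)$, for a circle action on $Y$ that rotates about a fixed circle through the point. So surgery on $S^1\times\mathrm{pt}\subset S^1\times Y$ gives $\partial(Y^\circ\times D^2)$, where $Y^\circ$ is $Y$ minus a ball.

Hence $B^*$ bounds a simply-connected $5$-dimensional handlebody with one $1$-handle and two $2$-handles. Handle slides following the Euclidean algorithm let us cancel the $1$-handle. Thus $B^*$ is an $S^2$-bundle over $S^2$. The fiber and the section of $B$ give a hyperbolic pair in it, so the bundle is trivial.
\end{proof}

\begin{lemma}\label{lem:N}
$N$ is simply connected and spin, and
\[
N\#(S^2\times S^2)\cong\#2(S^2\times S^2),\qquad N\#\CP\#\CPb\cong2\CP\#2\CPb .
\]
\end{lemma}

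\begin{proof}
\emph{The first piece.} Write $N=P\cup P_2\cup P_3\cup P_4$, where $P$ is the surgered $F_1\times F_4$. Regard $F_4$ as $T^2$ minus a disc. Then $P$ is the exterior of a copy of $F_1$ in $S^1\times Q$, where $Q$ is the mapping torus of a Dehn twist of $F_1$ along $b_1$, surgered along $a_1$ with the surface framing. The surgery compresses one fiber to a disc $\Delta$. Cutting $Q$ along $\Delta$ leaves $F_1\times I$ with one $2$-handle on each side, attached along $a_1$ and along its image $a_1^*$ under the twist or its inverse. These curves meet once. So $Q$ is a solid torus, and $F_1$ is a meridian disc with a trivial handle. In other words
\[
(S^1\times Q,\,F_1)=(T^2\times D^2,\,\Delta)\,\#\,(S^4,\,T_u),
\]
where $\Delta=\mathrm{pt}\times D^2$, and $T_u\subset S^3\subset S^4$ is the Heegaard torus, with its standard normal framing and with compressible curves $a_1$ and $a_1^*$.

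\smallskip\emph{The second piece.} We get $P\cup P_2$ by replacing the normal disc bundle of $F_1$ with the $F_2$-bundle $P_2$. Do this in each summand. The first becomes $\Sigma'\times D^2$. For the second, write $S^4=(S^1\times D^3)\cup(D^2\times S^2)$ and $T_u=S^1\times U$, where $U$ is an unknot, $S^1$ corresponds to $a_1$ and $U$ corresponds to $a_1^*$. The monodromy is trivial along $a_1$ and is $\phi^{\pm1}$ along $a_1^*$. So we are replacing $\nu U\subset D^3$ by a trefoil exterior whose meridian is the longitude of $U$. This gives $D^3$ again, and the second summand remains $S^4$.

Therefore $P\cup P_2$ is obtained from $\Sigma'\times D^2$ and $S^4$ by removing a neighborhood of a copy of $F_2$ from each and gluing. This is a neighborhood of the graph $a_2\cup b_2$, and graphs in $S^4$ are unknotted. So $P\cup P_2$ is $\Sigma'\times D^2$ surgered on two loops parallel to $a_2$ and $b_2$.

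\smallskip\emph{The other two pieces.} We have
\[
(\Sigma'\times D^2)\cup P_3\cup P_4=\bigl(P_3\cup(F_2\times D^2)\bigr)\cup\bigl(P_4\cup(F_4\times D^2)\bigr).
\]
The first term is the exterior of a fiber in $B$, with $a_2$ and $b_2$ the standard loops on the section. The second is the exterior of the section in $B$, which is $S^1\times(S^3\setminus\nu\kappa)$. So $N$ is the fiber sum of $B^*$ along a fiber with $B$ along the section. Equivalently, it is a knot surgery on $B^*$ using $\kappa$.

The exterior of the fiber in $B^*$ has fundamental group
\[
\bigl(\Z^2\rtimes\langle a_2,b_2\rangle\bigr)/\langle\!\langle a_2,b_2\rangle\!\rangle=\Z^2/(\phi-1)\Z^2=1 .
\]
The fundamental group of $S^1\times(S^3\setminus\nu\kappa)$ is normally generated by its boundary. Hence $N$ is simply connected.

\smallskip\emph{Stabilization.} We use two classical cobordisms; compare \cite{Go91,BS13,Bay}. The fiber sum gives a cobordism from $B^*\sqcup B$ to $N$, built by attaching $T^2\times D^2\times I$. It has one $1$-handle, two $2$-handles and one $3$-handle. Since $B^*$ is simply connected, the attaching circles of the $2$-handles can be moved into $B$, where they are the two standard loops on the section. By Lemma \ref{lem:B}, the level below the $3$-handle is $\#2(S^2\times S^2)$. This level is also the connected sum of $N$ with an $S^2$-bundle over $S^2$. So $N$ is spin and the bundle is trivial.

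Next, $S^3\setminus\nu\kappa$ is obtained from the exterior of the unknot by $\pm1$-surgery on a null-homologous crossing circle. The product of the trace with $S^1$ gives a cobordism from $B^*$ to $N$ with one $2$-handle and one $3$-handle. It is not spin, because the trace contains a closed surface of square $\pm1$. The cobordism is built from its middle level by attaching $3$-handles, so the middle level is not spin either. Both ends are spin and simply connected, so the middle level is $N\#\CP\#\CPb\cong B^*\#\CP\#\CPb\cong2\CP\#2\CPb$.
\end{proof}

\begin{corollary}\label{cor:nonzero}
Let $k\ge1$, and let $X$ be $\#2k(S^2\times S^2)$ or $2k\CP\#2k\CPb$. There is a class $c$ with $d(c)=-1$ and $c^2=8k$ for which $\FSW(\,\cdot\,,c)\colon\Tor(X)\to\Z$ is nonzero.
\end{corollary}

\begin{proof}
First let $k=1$. Let $T_0\subset N$ be the core torus and let $\mu$ be the meridian of $L$. As $N$ is simply connected, $H_1(E_0)$ is generated by $a_1$. Its quotient $H_1(M_0)$ by $\mu$ is infinite, because seven torus surgeries lower $b_1(\Sigma\times\Sigma')=8$ by at most seven. So $H_1(E_0)=\Z$, the torus $T_0$ is null-homologous, and $\mu\in\Pi$. Complete $\mu$ to a basis of $\Pi$ by the Lagrangian push-off $\ell$ of a curve on $L$, and consider
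\[
\lambda\in\{\mu,\ \mu+\ell,\ 2\mu+\ell\}.
\]

The spin structure of $N$ and the normal framing given by $\Pi$ induce a spin structure on $T_0$. Let $q$ be its quadratic form. Then $N_\lambda$ is spin exactly when $q(\lambda)=0$. The spin structure extends over a Seifert hypersurface for $T_0$, so $q$ has Arf invariant zero and takes both values on the three nonzero classes mod $2$. By Lemma \ref{lem:N} we can choose $\lambda$ among the three classes above so that $N_\lambda\cong X$.

The manifold $M=E_0(\lambda)$ is a surgery of multiplicity $1$ or $2$ on $L$. Its core $S$ has a dual class, since $\lambda$ bounds in $E_0$. By Lemma \ref{lem:symp}, $M$ has a symplectic form $\omega$ for which $S$ is symplectic. Let $M'$ be as in Lemma \ref{lem:discs}. Since $J$ is fibered of genus two, $M'$ is symplectic with canonical class
\[
c=K_M+4\,\PD[S]
\]
under the usual identification of homology groups \cite{Go95,FS}. This identification agrees with the one in Lemma \ref{lem:discs}: classes from $E_0$ form the orthogonal complement of the null vector $[S]$, and an isometry that fixes this complement pointwise is the identity. We have $c^2=2\chi(M')+3\sigma(M')=8$.

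Taubes \cite{Tau94,Tau95} proved that on a closed symplectic $4$-manifold with $b_2^+\ge2$ the canonical class $K$ has invariant $\pm1$, and every basic class $c'$ satisfies $|c'\cdot\omega|\le K\cdot\omega$. Thus $\SW(M',c)=\pm1$ and $\SW(M,c)=0$. Theorem \ref{thm:criterion} applies.

For $k>1$, take $k-1$ parallel copies of $L$ in $E_0$. Along each, form the fiber sum with a new copy of $(M_0,L)$, using the identity of the torus and the Lagrangian framings. Call the result $E_0^k$, and put $N^k=E_0^k(a_1)$. Near $L$ the construction is the product of the circle $a_4'$ with a $3$-dimensional one. There each parallel copy of $L$ is a zero-framed unknot, bounding a meridian disc of the surgery solid torus. So each fiber sum amounts to a connected sum with the surgery solid torus of a new copy of $N$. In four dimensions, it removes a neighborhood of the same framed loop from two copies of $N$ and glues the boundaries. The exterior of a loop in $N$ is $N\#(S^2\times D^2)$, and the two spin structures match. Therefore
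\[
N^k\cong N\,\#\,(k-1)\bigl(N\#(S^2\times S^2)\bigr)\cong N\,\#\,(2k-2)(S^2\times S^2).
\]
The isomorphisms $H_1(M_0)\cong\Z$ of all the copies fit together, so $H_1(E_0^k)=\Z$ and $\Pi$ is unchanged. By Lemma \ref{lem:symp}, applied to $\lambda$ and to $\mu$, the filling $E_0^k(\lambda)$ is a symplectic sum \cite{Go95} of $M$ with $k-1$ copies of $M_0$, and its core is symplectic. It has $\chi=4k$ and $\sigma=0$. The argument for $k=1$ now applies with $N^k$ in place of $N$.
\end{proof}

\section{The size of the Torelli group}

Corollary \ref{cor:nonzero} gives exotic diffeomorphisms of infinite order on the manifolds of signature zero. It remains to blow up, and to pass from one invariant to infinitely many.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The case $m=2$, $n\ge10$ is the theorem of Baraglia and Tomlin \cite{BT}. In every other case, Corollary \ref{cor:nonzero} and Lemma \ref{lem:blowup} give a class $c_0$ on $X$ with $\FSW(\,\cdot\,,c_0)\ne0$. Note that for $m=2$ and $n\le9$, all classes with $d(c)=-1$ have $c^2=10-n>0$.

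For each $f$ only finitely many invariants are nonzero, so we have a homomorphism
\[
\Tor(X)\longrightarrow\bigoplus_{d(c)=-1}\Z,\qquad f\longmapsto(\FSW(f,c))_c .
\]
The manifold $X$ is the connected sum of $S^2\times S^2$ with a simply-connected indefinite manifold. By Wall \cite{Wall}, every automorphism of its intersection form is induced by a diffeomorphism. The form is indefinite and unimodular of rank at least four, so the orbit of the nonzero class $c_0$ is infinite. By naturality, $\FSW(\,\cdot\,,c)\ne0$ for every $c$ in this orbit. Hence the image lies in no finite partial sum. It is therefore a free abelian group of countably infinite rank.
\end{proof}

Ruberman's argument \cite{Rub01} now gives a geometric consequence.

\begin{corollary}
The space of positive scalar curvature metrics has infinitely many components on $\#2(S^2\times S^2)$ and on $2\CP\#n\CPb$ for $2\le n\le9$.
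\end{corollary}

\begin{proof}
These manifolds are connected sums of manifolds of positive scalar curvature, so they carry such a metric $g$. Choose $f$ and $c$ with $\FSW(f,c)\ne0$. Along a path of positive scalar curvature metrics there are no solutions for small perturbations. If such a path joins $(f^i)^*g$ to $(f^j)^*g$, then $(i-j)\FSW(f,c)=0$, so $i=j$.
\end{proof}

\end{document}
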